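\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\epsg}{\epsilon_g}
\newcommand{\epsH}{\epsilon_H}
\newcommand{\tCG}{\mathrm{tCG}}

\title{Trust-Region Newton-CG Finds Strict Local Minimizers\\ in Smoothed Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Worst-case bounds for Newton-type methods in nonconvex optimization grow like a power of $1/\epsilon$ and certify only approximate stationarity. We show that both limitations disappear when the problem data contain a little noise. Let the objective have a Lipschitz Hessian and depend affinely on random data, for instance through a random linear term. We give a trust-region Newton-CG method that, with high probability, reaches the region of quadratic convergence of a strict local minimizer of the given instance. Its iteration count is polynomial in the dimension, the regularity constants, and the inverses of the noise level and the failure probability. Accuracy $\epsilon$ then costs $\cO(\log\log(1/\epsilon))$ further iterations. No convexity or strict-saddle property is assumed. The method takes classical Steihaug--Toint steps while the data follow a short random walk that ends at their true value. The same argument finds exact local optima in smoothed polynomial time for every combinatorial local search problem with linear costs, polynomially bounded integer features and polynomial-size neighborhoods, including Max-Cut on arbitrary graphs.
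\end{abstract}

\section{Introduction}

We study the computation of a local solution of
\begin{equation}\label{eq:prob}
\min_{x\in\R^n}\ F_c(x):=f(x)+c^T\Phi(x),
\end{equation}
where $f:\R^n\to\R$ and $\Phi:\R^n\to\R^m$ are smooth, $F_c$ may be nonconvex, and $c\in\R^m$ is a vector of data. The choice $\Phi(x)=x$ gives an arbitrary objective with a linear term. Nonlinear least squares also has this form, with the observations as data. The usual goal of complexity analysis is an \emph{$(\epsg,\epsH)$-stationary} point, meaning that
\begin{equation}\label{eq:sosp}
\|\nabla F_c(x)\|\le\epsg\quad\text{and}\quad\lambda_{\min}(\nabla^2F_c(x))\ge-\epsH .
\end{equation}

Curtis, Robinson, Royer, and Wright \cite{CRRW} set out to give such guarantees to a method that is used in practice. They added a regularization term and an eigenvalue oracle to trust-region Newton-CG. For $\epsH=\epsg^{1/2}$ they obtained bounds of $\tilde\cO(\epsg^{-3/2})$ iterations and $\tilde\cO(\epsg^{-7/4})$ Hessian-vector products. Matching worst-case lower bounds are now known. Yet these bounds do not describe the familiar behavior of Newton-type methods, for which a few more iterations give many more digits of a true local minimizer. It is natural to ask whether that behavior can be guaranteed for typical instances of \emph{every} smooth nonconvex problem.

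We answer this question in the smoothed model of Spielman and Teng \cite{ST}. The functions $f$ and $\Phi$ and the starting point are arbitrary, and $c$ carries noise of size $\sigma$. The method sees only the noisy instance and must solve that instance. Let $L$ be a Lipschitz constant of the Hessian and let $\Delta$ bound the initial optimality gap. Our main result, Theorem~\ref{thm:main}, shows that for small $\sigma$, with probability at least $1-5p$,
\begin{equation}\label{eq:headline}
\cO\!\left(\frac{m^3L^2\Delta^4}{p^{10}\sigma^6}\right)+\cO\!\left(\log\log\frac1\epsg\right)
\end{equation}
iterations suffice to satisfy \eqref{eq:sosp} for every $\epsH\ge0$. Moreover, the iterates converge quadratically to a strict local minimizer whose Hessian has smallest eigenvalue at least a constant times $p^3\sigma^2/(m\Delta)$. The steps need no regularization and no eigenvalue oracle. To our knowledge, this is the first smoothed polynomial bound for computing local minimizers of general smooth nonconvex functions.

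One cannot prove this by showing that noise makes all local minimizers well conditioned, because that is false (see Section~\ref{sec:practice}). We instead let the data perform a random walk with increments of size $h$, and take one trust-region step per increment. The increments have mean zero, so the expected total decrease achieved by the steps is at most $\Delta$. Whenever the iterate is not close to a well-conditioned minimizer, the next increment permits an expected decrease of order $h^{3/2}$. Now $K$ increments move the data by only about $h\sqrt K$, and we can make $h\sqrt K$ small while making $Kh^{3/2}$ large. Hence the iterate is close to a well-conditioned minimizer at most times. Finally, we arrange for the walk to arrive at $c$ at a random time. Because $c$ is noisy, this is statistically almost the same as starting the walk at $c$.

The argument works whenever the expected decrease is of larger order than $h^2$. In combinatorial local search it is of order $h$, which gives our second result, Theorem~\ref{thm:discrete}.

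\subsection{Outline}

The rest of this section fixes the model and reviews related work. Section~\ref{sec:walk} presents the random-walk scheme in abstract form. Section~\ref{sec:cg} proves two decrease estimates for the truncated conjugate gradient (CG) method, and Section~\ref{sec:tr} combines these ingredients to prove \eqref{eq:headline}. Section~\ref{sec:discrete} treats combinatorial problems. Examples and limitations appear in Section~\ref{sec:practice}, and open questions in Section~\ref{sec:conc}.

\subsection{Assumptions and notation}

Norms are Euclidean, and $B(x,\rho)$ is the closed ball with center $x$ and radius $\rho$. We reserve $c$ for the random input and write $b$ for a generic data vector. The common domain of $f$ and $\Phi$ is denoted by $\cY$. It is $\R^n$ except in Section~\ref{sec:discrete}, where it is finite. Arithmetic is exact. The functions, the starting point $x_0$, and all algorithmic parameters are fixed before $c$ is drawn.

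\begin{assumption}\label{as:noise}
There are constants $\sigma,\Delta>0$ and $p\in(0,1/5)$ and a compact set $\cC\subset\R^m$ such that
\begin{enumerate}
\item[(i)] $|\Prob(c\in A)-\Prob(c+u\in A)|\le\|u\|/\sigma$ for all Borel sets $A$ and all $u\in\R^m$;
\item[(ii)] $\Prob(B(c,\sigma)\subseteq\cC)\ge1-p$;
\item[(iii)] $F_b(x_0)-\inf_{\cY}F_b\le\Delta$ for all $b\in\cC$.
\end{enumerate}
\end{assumption}

Condition (i) holds for $c\sim N(\bar c,\sigma^2I)$ with any mean $\bar c$. It also holds, with $\sigma=1/(\phi\sqrt m)$, when the coordinates of $c$ are independent and have unimodal densities bounded by $\phi$. Indeed, shifting such a density by $t$ changes its law by at most $\phi|t|$ in total variation. Our algorithms use no information about the law of $c$ beyond the constants in the assumptions.

The next assumption is needed only for continuous problems. It concerns the set
\begin{equation}\label{eq:X}
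\cX:=\{x\in\R^n: F_b(x)\le F_b(x_0)\text{ for some }b\in\cC\}.
\end{equation}

\begin{assumption}\label{as:smooth}
The functions $f$ and $\Phi$ are twice continuously differentiable on $\R^n$. There are $\rho,L>0$ and $M\ge0$ such that, for all $x\in\cX$ and $b\in\cC$, the Hessian $\nabla^2F_b$ is $L$-Lipschitz on $B(x,\rho)$, and
\[
\|\Phi'(x)v\|\ge\|v\|\quad\text{and}\quad\|\Phi''(x)[v,v]\|\le M\|v\|^2\qquad\text{for all }v\in\R^n.
\]
\end{assumption}

The conditions on $\Phi$ hold with $M=0$ when $\Phi(x)=x$. A lower bound $\kappa\|v\|$ in place of $\|v\|$ is handled by rescaling $\Phi$ and $c$, which replaces $\sigma$ by $\kappa\sigma$. For $x\in\cX$, $b\in\cC$, $g=\nabla F_b(x)$, $H=\nabla^2F_b(x)$, and $\|s\|\le\rho$, we have the Taylor bounds
\begin{equation}\label{eq:taylor}
F_b(x+s)-F_b(x)\le g^Ts+\tfrac12s^THs+\tfrac L6\|s\|^3,\qquad
\|\nabla F_b(x+s)-g-Hs\|\le\tfrac L2\|s\|^2 .
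\end{equation}
They hold equally between any two points of $B(x,\rho)$.

\subsection{Literature review}

For functions with Lipschitz Hessian, the exponent $3/2$ is optimal for methods that use derivatives of any order \cite{CDHS}. The exponent $7/4$ is optimal for gradient-based methods, both deterministic \cite{Zhou} and randomized \cite{Zhang}. Lower bounds also persist in logarithmic dimension \cite{Wu}. At exponentially small tolerances, finding a stationary point of a smooth function is PLS-complete \cite{HZ}; see \cite{AH,FGHS} for hardness results on polynomials. Even testing whether a point is a local minimizer of a quartic is NP-hard \cite{MK}. Bounds of order $\log\log(1/\epsilon)$ are known for trust-region methods under a quantitative strict-saddle hypothesis \cite{GR}, whose constants enter the bound.

\paragraph{Generic and smoothed behavior}
For almost every linear perturbation, all critical points of a smooth function are nondegenerate; see \cite{SR,DIL} for extensions. Quantitative versions \cite{Yomdin} have constants that are exponential in the dimension. For \emph{global} optima of binary programs, Beier and V\"ocking \cite{BV} used an isolation argument to turn pseudopolynomial algorithms into smoothed polynomial ones. That argument does not apply to the local optimum that an algorithm happens to select. Theorem~\ref{thm:walk} can be read as a substitute for it.

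\paragraph{Combinatorial local search}
Approximate local optima can be found in polynomial time \cite{OPS}, whereas exact local Max-Cut is PLS-complete \cite{SY}. The FLIP method has quasipolynomial smoothed complexity \cite{ER}, and polynomial smoothed complexity on complete graphs \cite{ABPW}. The best bound we know for arbitrary graphs on $n$ vertices is $\phi\,n^{\cO(\sqrt{\log n})}$ \cite{CGVYZ}. See \cite{GGM} for other problems, and \cite{MS} for superpolynomial smoothed executions of 3-FLIP. These papers study the standard descent method. We use a different algorithm.

\paragraph{Related techniques}
Random homotopies whose intermediate instances have a controlled law are central to the work on Smale's 17th problem \cite{BP,BC}. There, complex roots can be followed continuously, whereas real local minimizers vanish and must be replaced. Our bound on the total decrease is related to the fact that the leader among random walks changes rarely, which is used in online learning \cite{DLN}. Random perturbations are a standard way to leave saddle points \cite{Jin}, and CG with a random right-hand side is known to detect negative curvature \cite{ROW}.

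\section{A random-walk continuation method}\label{sec:walk}

This section uses only Assumption~\ref{as:noise}. Throughout, $\xi$ and $\xi_1,\xi_2,\dots$ are independent and uniformly distributed on $\{-h,h\}^m$, so that $\|\xi\|=h\sqrt m$.

\subsection{The algorithm}

A \emph{step rule} is a Borel map $T$ that takes a point $x\in\cY$, data $b$, and an increment $\xi$, and returns a point of $\cY$. Its \emph{gain} is the decrease that it achieves for the new data:
\[
G(x,b,\xi):=F_{b+\xi}(x)-F_{b+\xi}(T(x,b,\xi)).
\]
Fix a Borel set $\cX\subseteq\cY$ containing $x_0$. Fix also a Borel set $\cG\subseteq\cX\times\cC$ of pairs $(x,b)$ for which we regard $x$ as a solution of the instance $b$.

\begin{definition}\label{def:yield}
The rule $T$ has \emph{yield} $\gamma>0$ for $\cG$ if the following hold whenever $x\in\cX$ and $B(b,h\sqrt m)\subseteq\cC$:
\begin{enumerate}
\item[(i)] $T(x,b,\xi)\in\cX$ and $G(x,b,\xi)\ge0$ for every $\xi$;
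\item[(ii)] $\E_\xi\,G(x,b,\xi)\ge\gamma$ if $(x,b)\notin\cG$.
\end{enumerate}
\end{definition}

Algorithm~\ref{alg:walk} displaces the data by a sum of random increments and then restores them one increment at a time. It ends with $b_\tau=c$.

\begin{algorithm}[ht]
\caption{Random-Walk Continuation}\label{alg:walk}
\begin{algorithmic}[1]
\REQUIRE Data $c$; starting point $x_0$; step rule $T$; increment size $h>0$; horizon $K\ge1$.
\STATE Draw $\tau$ uniformly from $\{0,\dots,K-1\}$, and draw $\xi_1,\dots,\xi_K$.
\STATE Set $b_0\gets c-(\xi_1+\dots+\xi_\tau)$.\label{line:shift}
\FOR{$t=0,\dots,\tau-1$}
\STATE Set $x_{t+1}\gets T(x_t,b_t,\xi_{t+1})$ and $b_{t+1}\gets b_t+\xi_{t+1}$.\label{line:rec}
\ENDFOR
\STATE \textbf{return} $x_\tau$.
\end{algorithmic}
\end{algorithm}

\subsection{Failure probability}

In Algorithm~\ref{alg:walk}, the vector $b_0$ depends on the future increments. We first analyze the recursion without this dependence.

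\begin{lemma}\label{lem:forward}
Let Assumption~\ref{as:noise} hold, let $T$ have yield $\gamma$ for $\cG$, and let $h\sqrt m\le\sigma/2$. Fix a deterministic $b_0$ with $B(b_0,\sigma)\subseteq\cC$, and define $(x_t,b_t)$ for $t\le K$ by line~\ref{line:rec}. If $\tau$ is uniform on $\{0,\dots,K-1\}$ and independent of the increments, then
\[
\Prob\big((x_\tau,b_\tau)\notin\cG\big)\le\frac{\Delta}{K\gamma}+\frac{2h\sqrt{mK}}{\sigma}.
\]
\end{lemma}

\begin{proof}
Let $S_t:=\xi_1+\dots+\xi_t$. Let $\nu$ be the first $t<K$ with $\|S_t\|>\sigma/2$, and put $\nu=K$ if there is none. For $t<\nu$ we have $B(b_t,h\sqrt m)\subseteq B(b_0,\sigma)\subseteq\cC$. Thus $b_\nu\in\cC$, and by induction $x_t\in\cX$ for all $t\le\nu$.

Define $V_t:=F_{b_t}(x_t)-F_{b_t}(x_0)$ and $G_{t+1}:=G(x_t,b_t,\xi_{t+1})$. Since $F_b$ is affine in $b$,
\begin{equation}\label{eq:telescope}
V_{t+1}-V_t=\xi_{t+1}^T\big(\Phi(x_t)-\Phi(x_0)\big)-G_{t+1}.
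\end{equation}
The pair $(x_t,b_t)$ and the event $\{t<\nu\}$ are determined by $\xi_1,\dots,\xi_t$. The first term on the right of \eqref{eq:telescope} therefore has mean zero on that event. All variables take finitely many values, so they are integrable. We sum \eqref{eq:telescope} over $t<\nu$ and use $V_0=0$, $V_\nu\ge-\Delta$, and Definition~\ref{def:yield} to obtain
\[
\Delta\ \ge\ \sum_{t=0}^{K-1}\E\big[\mathbf 1_{\{t<\nu\}}G_{t+1}\big]\ \ge\ \gamma\sum_{t=0}^{K-1}\Prob\big(t<\nu,\ (x_t,b_t)\notin\cG\big).
\]
Hence $\Prob(\tau<\nu,\ (x_\tau,b_\tau)\notin\cG)\le\Delta/(K\gamma)$. Finally, $\|S_t\|$ is a submartingale and $\E\|S_K\|\le h\sqrt{mK}$. Doob's maximal inequality gives
\[
\Prob(\tau\ge\nu)\le\Prob\Big(\max_{t\le K}\|S_t\|>\sigma/2\Big)\le 2h\sqrt{mK}/\sigma.\qedhere
\]
\end{proof}

The noise in $c$ now lets us pass from a walk that starts at $c$ to one that ends there.

\begin{theorem}\label{thm:walk}
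Let Assumption~\ref{as:noise} hold and let $T$ have yield $\gamma\le\Delta$ for $\cG$. If
\begin{equation}\label{eq:cond}
\frac{h^2}{\gamma}\le\frac{p^3\sigma^2}{2m\Delta}\qquad\text{and}\qquad K=\left\lceil\frac{\Delta}{p\gamma}\right\rceil,
\end{equation}
then the output of Algorithm~\ref{alg:walk} satisfies $(x_\tau,c)\in\cG$ with probability at least $1-5p$, taken over $c$ and the random choices of the algorithm.
\end{theorem}

\begin{proof}
We have $K\le2\Delta/(p\gamma)$, so \eqref{eq:cond} gives $h\sqrt{mK}\le p\sigma$. In particular, $h\sqrt m\le\sigma/2$.

Write $\omega:=(\tau,\xi_1,\dots,\xi_K)$, which is independent of $c$, and let $S_\tau:=\xi_1+\dots+\xi_\tau$. Let $A_\omega$ be the set of vectors $b_0$ for which the recursion in line~\ref{line:rec} gives $(x_\tau,b_\tau)\notin\cG$. By line~\ref{line:shift}, the algorithm fails exactly when $c-S_\tau\in A_\omega$. For each fixed $\omega$, Assumption~\ref{as:noise}(i) gives
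\[
\Prob(c-S_\tau\in A_\omega\mid\omega)\le\Prob(c\in A_\omega\mid\omega)+\|S_\tau\|/\sigma .
\]
Averaging over $\omega$ and using $\E\|S_\tau\|\le h\sqrt{mK}\le p\sigma$, we bound the failure probability by $\Prob(c\in A_\omega)+p$.

To estimate $\Prob(c\in A_\omega)$, condition on $c$. The event $B(c,\sigma)\not\subseteq\cC$ has probability at most $p$. Outside this event, Lemma~\ref{lem:forward} with $b_0=c$ bounds the conditional probability by $p+2p$. The total is $5p$.
\end{proof}

\section{Solving the subproblems inexactly}\label{sec:cg}

We need a step that exploits a direction of small or negative curvature without being told that direction. The classical truncated CG step has this property.

\subsection{A truncated CG method}

Algorithm~\ref{alg:cg} is the method of Steihaug and Toint \cite{Steihaug,Toint} for the model $q(s):=g^Ts+\frac12s^THs$ on the ball $\|s\|\le\delta$, with an absolute residual tolerance.

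\begin{algorithm}[ht]
\caption{$\tCG(g,H,\delta,\zeta)$}\label{alg:cg}
\begin{algorithmic}[1]
\REQUIRE Vector $g$; symmetric matrix $H$; radius $\delta>0$; tolerance $\zeta\ge0$.
\STATE Set $y_0\gets0$, $r_0\gets g$, and $d_0\gets-g$.
\FOR{$j=0,1,2,\dots$}
\STATE If $\|r_j\|\le\zeta$, \textbf{return} $y_j$.\label{line:res}
\STATE If $d_j^THd_j>0$, set $\alpha_j\gets\|r_j\|^2/d_j^THd_j$ and $y_{j+1}\gets y_j+\alpha_jd_j$.
\STATE If $d_j^THd_j\le0$ or $\|y_{j+1}\|\ge\delta$, \textbf{return} the point $y_j+td_j$ with $t>0$ and norm $\delta$.\label{line:bnd}
\STATE Set $r_{j+1}\gets r_j+\alpha_jHd_j$ and $d_{j+1}\gets-r_{j+1}+(\|r_{j+1}\|^2/\|r_j\|^2)\,d_j$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

We use the following standard facts \cite[Chapters~5 and~7]{NW}. The residuals $r_j=g+Hy_j$ are mutually orthogonal, so at most $n$ products with $H$ are formed. We have $r_j^Td_j=-\|r_j\|^2$, and $(g+Hy_j)^Ty_j=0$ for every $y_j$ that is defined. If $H\succ0$, then $\|y_j\|\le\|H^{-1}g\|$. Unrolling the recursion for $d_j$ gives
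\begin{equation}\label{eq:dj}
d_j=-\|r_j\|^2\sum_{i=0}^j\frac{r_i}{\|r_i\|^2}.
\end{equation}

\subsection{Model decrease}

Our first estimate applies when the gradient has a component along an eigenvector with a small or negative eigenvalue.

\begin{lemma}\label{lem:flat}
Let $\mu\ge0$, and let $v$ be a unit eigenvector of $H$ with eigenvalue $\lambda\le\mu$. If $a:=|v^Tg|-\mu\delta>\zeta$, then $s=\tCG(g,H,\delta,\zeta)$ satisfies $-q(s)\ge a\delta/2$.
\end{lemma}

\begin{proof}
Choose the sign of $v$ so that $v^Tg>0$. We claim that $v^Tr_j\ge a$ for every residual that is computed. If $\lambda\ge0$, this follows from $v^Tr_j=v^Tg+\lambda v^Ty_j$ and $\|y_j\|<\delta$. If $\lambda<0$, we use induction, starting from $v^Tr_0\ge a$. When $v^Tr_i\ge a$ for all $i\le j$, formula \eqref{eq:dj} gives $v^Td_j<0$, and then $v^Tr_{j+1}=v^Tr_j+\alpha_j\lambda v^Td_j\ge v^Tr_j$. This proves the claim.

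It follows that the test in line~\ref{line:res} is never met. The polygonal path from $0$ through the iterates to $s$ therefore ends on the boundary and has length at least $\delta$.

Let $\Sigma_j:=\sum_{i\le j}\|r_i\|^{-2}$, and let $\bar r_j:=\Sigma_j^{-1}\sum_{i\le j}r_i/\|r_i\|^2$, a convex combination of the residuals. Orthogonality and \eqref{eq:dj} give $\|\bar r_j\|=\Sigma_j^{-1/2}$ and $\|d_j\|=\|r_j\|^2\Sigma_j^{1/2}$. Hence
\[
\|r_j\|^2/\|d_j\|=\|\bar r_j\|\ge v^T\bar r_j\ge a .
\]
The $j$th segment of the path runs from $y_j$ to $y_j+td_j$, where $t\,d_j^THd_j\le\|r_j\|^2$. Along it, the model decreases by
\[
t\|r_j\|^2-\tfrac12t^2d_j^THd_j\ \ge\ \tfrac12t\|r_j\|^2\ \ge\ \tfrac12a\,\|td_j\|.
\]
Summing over the segments gives the result.
\end{proof}

The second estimate covers the strongly convex case.

\begin{lemma}\label{lem:convex}
If $H\succeq\mu I$ with $\mu>0$, then $s=\tCG(g,H,\delta,\zeta)$ satisfies
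\[
-q(s)\ge\tfrac12\min\{\mu\delta^2,\ g^TH^{-1}g-\zeta^2/\mu\}.
\]
\end{lemma}

\begin{proof}
If $s$ is returned in line~\ref{line:res}, then $r=g+Hs$ has norm at most $\zeta$, and $-q(s)=\frac12g^TH^{-1}g-\frac12r^TH^{-1}r$. Otherwise, $\|s\|=\delta$ and $s$ lies between $y_j$ and $y_{j+1}$. The convex function $y\mapsto(g+Hy)^Ty=q(y)+\frac12y^THy$ vanishes at both of these points, so it is nonpositive at $s$. Thus $-q(s)\ge\frac12s^THs\ge\frac12\mu\delta^2$.
\end{proof}

\section{A trust-region Newton-CG method}\label{sec:tr}

Assumptions~\ref{as:noise} and~\ref{as:smooth} are in force in this section, and $\cX$ is given by \eqref{eq:X}.

\subsection{The algorithm}

With the convention $1/0=\infty$, define
\begin{equation}\label{eq:params}
\begin{gathered}
\bar\delta:=\min\Big\{\frac\rho2,\ \Big(\frac\Delta L\Big)^{1/3},\ \frac1{16M\sqrt m}\Big\},\qquad
\delta:=\min\Big\{\bar\delta,\ \frac{p^3\sigma^2}{6000\,mL\Delta}\Big\},\\
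h:=16L\delta^2,\qquad K:=\Big\lceil\frac{11\Delta}{pL\delta^3}\Big\rceil,\qquad
N:=1+\Big\lceil\log_2\log_4\Big(4+\frac{4L\delta^2}{\epsg}\Big)\Big\rceil .
\end{gathered}
\end{equation}
Only $N$ depends on the tolerance. Our step rule $T(x,b,\xi)$ computes
\begin{equation}\label{eq:rule}
s=\tCG\big(\nabla F_{b+\xi}(x),\ \nabla^2F_b(x),\ \delta,\ L\delta^2\big)
\end{equation}
and returns whichever of $x$, $x+s$, and $x_0$ has the smallest value of $F_{b+\xi}$, breaking ties in that order. The comparison with $x_0$ serves only to keep the iterates in $\cX$. When $\Phi(x)=x$, the walk leaves the Hessian unchanged and simply adds a small, slowly varying vector to the gradient.

\begin{algorithm}[ht]
\caption{Trust-Region Newton-CG with Random-Walk Continuation}\label{alg:tr}
\begin{algorithmic}[1]
\REQUIRE Data $c$; starting point $x_0$; parameters \eqref{eq:params}.
\STATE Run Algorithm~\ref{alg:walk} with the rule \eqref{eq:rule}, and call its output $z_0$.
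\FOR{$k=0,\dots,N-1$}
\STATE Set $g_k\gets\nabla F_c(z_k)$, $H_k\gets\nabla^2F_c(z_k)$, and $\zeta_k\gets\min\{L\delta^2/2,\ \|g_k\|^2/(8L\delta^2)\}$.
\STATE Set $s_k\gets\tCG(g_k,H_k,2\delta,\zeta_k)$ and $z_{k+1}\gets z_k+s_k$.
\ENDFOR
\STATE \textbf{return} $z_N$.
\end{algorithmic}
\end{algorithm}

\subsection{Complexity}

Let $\cG$ be the set of pairs $(x,b)\in\cX\times\cC$ for which $g=\nabla F_b(x)$ and $H=\nabla^2F_b(x)$ satisfy
\begin{equation}\label{eq:good}
H\succ4L\delta I\qquad\text{and}\qquad g^TH^{-1}g\le4L\delta^3 .
\end{equation}
We first show that, outside $\cG$, a random increment produces an expected gain of order $h^{3/2}$.

\begin{lemma}\label{lem:yield}
The rule \eqref{eq:rule} has yield $\gamma=L\delta^3/11$ for $\cG$.
\end{lemma}

\begin{proof}
Let $x\in\cX$ and $B(b,h\sqrt m)\subseteq\cC$. Part (i) of Definition~\ref{def:yield} holds because the rule compares its trial point with $x$ and $x_0$.

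For part (ii), let $g$ and $H$ be as in \eqref{eq:good}. Put $\tilde g:=\nabla F_{b+\xi}(x)=g+\Phi'(x)^T\xi$ and $q(s):=\tilde g^Ts+\frac12s^THs$. Since $\delta\le\bar\delta$, we have $M\|\xi\|=16ML\delta^2\sqrt m\le L\delta$, and therefore $s^T\nabla^2F_{b+\xi}(x)s\le s^THs+L\delta^3$. Applying \eqref{eq:taylor} to $F_{b+\xi}$ gives
\[
G(x,b,\xi)\ge-q(s)-\tfrac23L\delta^3 .
\]
Thus the gain is at least $L\delta^3$ whenever $-q(s)\ge\frac{15}8L\delta^3$. The gain is never negative and $3/32>1/11$. It therefore suffices to show that this event has probability at least $3/32$ when \eqref{eq:good} fails.

Suppose first that $\lambda_{\min}(H)\le4L\delta$, and let $v$ be a corresponding unit eigenvector. It does not depend on $\xi$. We have $v^T\tilde g=v^Tg+Z$, where $Z:=\xi^T\Phi'(x)v$ is a weighted sum of independent signs. Hence $\E Z^2\ge h^2$ and $\E Z^4\le3(\E Z^2)^2$, and the Paley--Zygmund inequality gives
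\[
\Prob(|Z|\ge h/2)\ge(3/4)^2/3=3/16 .
\]
At least one of $|v^Tg+Z|$ and $|v^Tg-Z|$ is at least $|Z|$, and $Z$ is symmetric. So, with probability at least $3/32$, we have $|v^T\tilde g|\ge h/2=8L\delta^2$. In that event, Lemma~\ref{lem:flat} applies with $\mu=4L\delta$ and $a\ge4L\delta^2>\zeta=L\delta^2$. It gives $-q(s)\ge2L\delta^3$.

Suppose instead that $H\succ4L\delta I$ and $g^TH^{-1}g>4L\delta^3$. The function $u\mapsto u^TH^{-1}u$ is convex, so its value at one of the two points $g\pm\Phi'(x)^T\xi$ is at least its value at $g$. Hence $\tilde g^TH^{-1}\tilde g>4L\delta^3$ with probability at least $1/2$. In that event, Lemma~\ref{lem:convex} gives $-q(s)\ge\frac12(4-\frac14)L\delta^3=\frac{15}8L\delta^3$.
\end{proof}

Next we verify, by an argument of Kantorovich type, that \eqref{eq:good} implies quadratic convergence.

\begin{lemma}\label{lem:local}
Suppose that $(z_0,c)\in\cG$, and continue the loop of Algorithm~\ref{alg:tr} indefinitely. Then $\nabla^2F_c\succeq2L\delta I$ on $B(z_0,2\delta)$, the iterates stay in this ball, and they converge to a strict local minimizer $x^*$ of $F_c$. For all $k\ge1$,
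\begin{equation}\label{eq:quad}
\|g_k\|\le4L\delta^2\cdot4^{-2^{k-1}}\qquad\text{and}\qquad\|z_k-x^*\|\le\|g_k\|/(2L\delta).
\end{equation}
\end{lemma}

\begin{proof}
The Hessian bound follows from \eqref{eq:good}, Lipschitz continuity, and $2\delta\le\rho$. Whenever $z_k\in B(z_0,2\delta)$ and $\|H_k^{-1}g_k\|\le\delta$, the CG iterates do not reach the boundary. Then $\|s_k\|\le\|H_k^{-1}g_k\|$ and $\|g_k+H_ks_k\|\le\zeta_k$. If also $z_{k+1}\in B(z_0,2\delta)$, the Taylor bound gives
\begin{equation}\label{eq:onestep}
\|g_{k+1}\|\le\zeta_k+\tfrac L2\|s_k\|^2 .
\end{equation}
By \eqref{eq:good}, $\|H_0^{-1}g_0\|^2\le g_0^TH_0^{-1}g_0/(4L\delta)\le\delta^2$. Thus $\|s_0\|\le\delta$ and $\|g_1\|\le L\delta^2$, which is the first bound in \eqref{eq:quad} for $k=1$.

Suppose that this bound holds for $1,\dots,k$ and that $z_1,\dots,z_k$ lie in the ball. For $1\le i\le k$,
\[
\|s_i\|\le\|H_i^{-1}g_i\|\le\|g_i\|/(2L\delta)\le2\delta\cdot4^{-2^{i-1}} .
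\]
These bounds sum to less than $2\delta/3$, so $z_{k+1}\in B(z_0,5\delta/3)$. Now \eqref{eq:onestep} gives $\|g_{k+1}\|\le\|g_k\|^2/(4L\delta^2)$, which completes the induction.

The steps are summable, so the iterates converge to a point $x^*\in B(z_0,5\delta/3)$ with $\nabla F_c(x^*)=0$. Strong convexity on $B(z_0,2\delta)$ shows that $x^*$ is a strict local minimizer and gives the second bound in \eqref{eq:quad}.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{as:noise} and~\ref{as:smooth} hold, and let $\epsg>0$. Algorithm~\ref{alg:tr} performs at most
\[
K+N=\cO\left(\frac{m^3L^2\Delta^4}{p^{10}\sigma^6}+\frac{\Delta}{pL\bar\delta^3}+\log\log\Big(4+\frac{L\delta^2}{\epsg}\Big)\right)
\]
iterations, where the implied constant is absolute. Each iteration uses one gradient, at most three function values, and at most $n$ Hessian-vector products. With probability at least $1-5p$, the function $F_c$ has a strict local minimizer $x^*$ such that
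\[
\|\nabla F_c(z_N)\|\le\epsg,\qquad\|z_N-x^*\|\le\frac{\epsg}{2L\delta},
\]
and the smallest eigenvalue of $\nabla^2F_c$, at both $z_N$ and $x^*$, is at least
\[
2L\delta=\min\Big\{2L\bar\delta,\ \frac{p^3\sigma^2}{3000\,m\Delta}\Big\}.
\]
\end{theorem}

\begin{proof}
The operation counts follow from \eqref{eq:params}. By Lemma~\ref{lem:yield}, the step rule has yield $\gamma=L\delta^3/11$, and $\gamma\le\Delta$ because $\delta\le\bar\delta$. Moreover, $K=\lceil\Delta/(p\gamma)\rceil$ and
\[
\frac{h^2}\gamma=2816\,L\delta\le\frac{p^3\sigma^2}{2m\Delta}.
\]
Theorem~\ref{thm:walk} shows that $(z_0,c)\in\cG$ with probability at least $1-5p$. In that event, Lemma~\ref{lem:local} and the choice of $N$ give the remaining claims.
\end{proof}

\section{A combinatorial local search method}\label{sec:discrete}

Now let $\cY$ be finite, let $\Phi:\cY\to\mathbb Z^m$, and let each $x\in\cY$ have a neighborhood $\mathcal N(x)\subseteq\cY$. A point $x$ is a \emph{local optimum} of $F_c$ if $F_c(y)\ge F_c(x)$ for all $y\in\mathcal N(x)$. We assume that
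\begin{equation}\label{eq:separate}
y\in\mathcal N(x)\ \text{ and }\ \Phi(y)=\Phi(x)\quad\Longrightarrow\quad f(y)\ge f(x).
\end{equation}
This holds when $f\equiv0$, the usual case of linear costs. It also holds for every $f$ when $\Phi$ is injective. The \emph{best-neighbor rule} returns a minimizer of $F_{b+\xi}$ over $\{x\}\cup\mathcal N(x)$, with ties broken in a fixed order.

\begin{theorem}\label{thm:discrete}
Let Assumption~\ref{as:noise} and \eqref{eq:separate} hold. Run Algorithm~\ref{alg:walk} with the best-neighbor rule and
\[
h=\min\Big\{2\Delta,\ \frac{p^3\sigma^2}{4m\Delta}\Big\},\qquad
K=\Big\lceil\max\Big\{\frac1p,\ \frac{8m\Delta^2}{p^4\sigma^2}\Big\}\Big\rceil .
\]
It performs fewer than $K$ neighborhood searches and returns an exact local optimum of $F_c$ with probability at least $1-5p$.
\end{theorem}

\begin{proof}
Take $\cX=\cY$, and let $\cG$ consist of the pairs $(x,b)\in\cY\times\cC$ for which $x$ is a local optimum of $F_b$. The gain is always nonnegative. Suppose that $y\in\mathcal N(x)$ satisfies $F_b(y)<F_b(x)$. By \eqref{eq:separate}, the integer vector $u:=\Phi(x)-\Phi(y)$ is nonzero, say $|u_i|\ge1$. The gain is at least $\max\{0,\xi^Tu\}$. Symmetry, followed by Jensen's inequality conditional on the $i$th coordinate of $\xi$, gives
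\[
\E\,G(x,b,\xi)\ge\tfrac12\E|\xi^Tu|\ge\tfrac12h|u_i|\ge\tfrac12h .
\]
Thus the rule has yield $\gamma=h/2\le\Delta$. The stated parameters satisfy \eqref{eq:cond}, and Theorem~\ref{thm:walk} applies.
\end{proof}

Suppose in particular that $f\equiv0$, that $\pm\Phi$ takes values in $\{0,1\}^m$, and that the weights are independent with unimodal densities on $[-1,1]$ bounded by $\phi$. We may take $\sigma=1/(\phi\sqrt m)\le2$, $\cC=[-3,3]^m$, and $\Delta=3m$. This gives
\[
K=\cO(m^4\phi^2/p^4).
\]
The bound covers Max-Cut on any graph with $m$ edges, under flips of any fixed number of vertices. It also covers weighted Max-SAT, $k$-opt for the traveling salesman problem with fixed $k$, and, through Rosenthal's potential, pure Nash equilibria of congestion games with explicitly listed strategies. Gaussian weights give polynomial bounds in the same way.

Local optimality can be tested, so we may repeat the method with $p=2^{-3},2^{-4},\dots$ until it succeeds. The resulting algorithm is always correct, and it needs more than $\cO(m^4\phi^2/p^4)$ searches with probability $\cO(p)$. This is polynomial smoothed complexity in the sense of \cite{BV}, for the class of densities above.

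\section{Practical considerations}\label{sec:practice}

\paragraph{Examples}
Fix an integer $\ell\ge2$. Let $F_c(x)=\|x\|^{2\ell}+P(x)+c^Tx$, where $P$ is any polynomial of degree less than $2\ell$ with coefficients in $[-1,1]$, and $c\sim N(0,\sigma^2I)$ with $\sigma\le1$. Take $x_0=0$, $\rho=1$, and $\cC=B(0,\sigma(1+\sqrt{n/p}))$. Then $\cX$ lies in a ball whose radius is polynomial in $n$ and $1/p$, and $L$ and $\Delta$ are polynomially bounded as well. With probability at least $1-5p$, we thus compute a strict local minimizer to within distance $\epsilon$ using $\mathrm{poly}(n,1/\sigma,1/p)\cdot\log\log(4+1/\epsilon)$ arithmetic operations.

For least squares, $\frac12\|R(x)-w\|^2$ differs from $\frac12\|R(x)\|^2-w^TR(x)$ by a constant. If the Jacobian of $R$ has smallest singular value at least $\kappa$ on $\cX$, we take $\Phi=-R/\kappa$ and $c=\kappa w$. The measurement noise in $w$ then supplies Assumption~\ref{as:noise}(i). The residual need not be small.

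\paragraph{Noise does not remove ill-conditioned minimizers}
Let $\psi$ and $\theta$ be smooth, with $\psi(t)=\frac12(|t|-1)^2$ and $\theta(t)=\operatorname{sign}(t)$ for $|t|\ge\frac12$. For $(u,y)\in\R^k\times\R$, put
\[
f(u,y)=\sum_{i=1}^k\psi(u_i)+y\sum_{i=1}^k2^{-i}\theta(u_i)+2^{-k}y^2+\max\{0,|y|-1\}^3 ,
\]
and add any linear term with $\|c\|_\infty<\frac12$. There are signs $e_i$ for which $\beta:=c_{k+1}+\sum_i2^{-i}e_i$ satisfies $|\beta|\le2^{-k}$. The point with $u_i=e_i-c_i$ and $y=-2^{k-1}\beta$ is then a local minimizer, and its smallest Hessian eigenvalue is $2^{1-k}$. The constants $L$ and $\Delta$ are polynomial in $k$. So every small perturbation has an exponentially ill-conditioned minimizer, and Theorem~\ref{thm:main} depends on how the method selects among minimizers.

\paragraph{Sharpness}
The factor $\sigma^2/\Delta$ in the curvature bound cannot be improved. For $F_c(x)=\frac\lambda2x^2+cx$ with $x_0=0$ and $c$ uniform on $[0,\sigma]$, Assumption~\ref{as:noise} holds with $\Delta=2\sigma^2/\lambda$. A dependence on $\log(1/\sigma)$ in place of $1/\sigma$ is also not to be expected. When $\Phi(x)=x$, a stationary point of $F_c$ has $\|\nabla f\|=\|c\|$, so worst-case lower bounds apply at the tolerance $\|c\|$. Similarly, for Max-Cut with integer weights, noise below $1/(2m)$ per edge creates no new local optimum.

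\paragraph{Limitations}
The exponents and constants in Theorem~\ref{thm:main} are large, and we do not claim that they are optimal. We have not tested the method numerically, and the parameters \eqref{eq:params} are meant for the analysis. In an implementation, the certificate \eqref{eq:good} can be checked by Cholesky factorization, so one could start with a short walk and lengthen it on failure. Our bounds hold with high probability and do not bound the expected time until success. Finally, Assumption~\ref{as:noise}(i) is stronger than the bound on densities used in \cite{ER,ABPW,CGVYZ}.

\section{Conclusion}\label{sec:conc}

For objectives with Lipschitz Hessian and noisy data, classical trust-region Newton-CG steps combined with a short random walk compute a strict local minimizer in polynomial time, with doubly logarithmic dependence on the accuracy. The proof uses only that the objective is affine in its data, and that an unsolved instance responds to a random increment of size $h$ with an expected gain much larger than $h^2$. The same two properties give exact local optima for combinatorial problems.

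Two questions remain open. The first is whether the walk can be omitted; our results say nothing about the smoothed complexity of the unmodified trust-region method or of FLIP. The second concerns inequality constraints. At a constraint that is active with zero multiplier, the gain may be only of order $h^2$, so nonconvex quadratic programming over a box \cite{FGHS} requires a further idea.

\end{document}
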